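\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,dsfont}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\Hb{\mathbb{H}}
\newcommand\Hbar{\overline{\mathbb{H}}}
\newcommand\Tb{\mathbb{T}}
\newcommand\Pb{\mathbb{P}}
\newcommand\Eb{\mathbb{E}}
\newcommand\Lcal{\mathcal{L}}
\newcommand\Mcal{\mathcal{M}}
\newcommand\Ncal{\mathcal{N}}
\newcommand\Pcal{\mathcal{P}}
\newcommand\Fcal{\mathcal{F}}
\newcommand\Ucal{\mathcal{U}}
\newcommand\dd{\mathrm{d}}
\newcommand\ii{\mathrm{i}}
\newcommand\ee{\mathrm{e}}
\newcommand\one{\mathds{1}}
\newcommand\jb[1]{\langle #1\rangle}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\step[1]{\medskip\noindent$\rhd$ \textsc{#1}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
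\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\Large\bf Multifractal eigenfunction statistics\\ for the Anderson model on finite trees
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\leftskip=2truecm \rightskip=2truecm \small
\noindent{\slshape\bfseries Summary.} We study the Anderson model on a finite regular tree with $N$ vertices. Physicists have predicted that the amplitudes of its eigenfunctions at the root are multifractal in a regime where the infinite tree is delocalised. We prove this prediction and compute the exponents, both at the root and at any vertex macroscopically far from the leaves. The result holds for every branching number, every disorder strength and every energy inside the spectrum, and it covers uniform, Gaussian and Cauchy potentials. It shows that the root is shared by about $N^D$ eigenfunctions, where $D>0$ on the absolutely continuous spectrum of the infinite tree, and $D<1$ however weak the disorder. The exponents are read off the Markov additive spine of a multitype branching random walk whose types are real Green functions. To define this spine, we prove that the real self-consistent equation of Abou-Chacra, Anderson and Thouless has a unique solution, which attracts every initial law.
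\par}

\bigskip

\section{Introduction}

Abou-Chacra, Anderson and Thouless \cite{AAT} observed that on a tree the self-consistent theory of localisation becomes exact. The infinite regular tree has since been one of the few graphs on which both phases of the Anderson model are accessible. Klein \cite{Kle} established absolutely continuous spectrum at weak disorder. Aizenman and Warzel \cite{AW13} found a criterion for it which nearly complements the criterion for localisation. More recently, Aggarwal and Lopatto \cite{AL} proved that mobility edges exist when the degree is large, and Liu and Lopatto \cite{LL} carried this over to random regular graphs.

A \emph{finite} regular tree, or Cayley tree, is a different matter, because a positive fraction of its $N$ vertices are leaves. Consider the weights $|\psi_j(o)|^2$ that the normalised eigenfunctions give to the root. They add up to $1$. In an ergodic phase this mass is shared by order $N$ eigenfunctions, and in a localised phase by a bounded number of them. Following work of Monthus and Garel \cite{MG} on transmission coefficients, Tikhonov and Mirlin \cite{TM} predicted a third behaviour in a large part of the delocalised phase. The moments $\sum_j|\psi_j(o)|^{2q}$ should scale with non-trivial powers of $N$, determined by the speed and the decay rate of a travelling front. Sonner, Tikhonov and Mirlin \cite{STM} further predicted that these powers vary linearly as the root is replaced by a vertex closer to the leaves. Their computations concern a $\sigma$-model and are supported by numerics for the Anderson model. In the $\sigma$-model, ergodicity is restored at weak disorder. Whether the Anderson model has such a second transition has been debated, see \cite{KAI,BT}.

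Little of this picture has been proved. Aizenman and Warzel \cite{AW06} showed that the eigenvalues of large finite trees have Poisson statistics even at weak disorder, a result governed by the vertices near the leaves. Poudevigne-Auboiron and Wildemann \cite{PW} established a multifractal phase on finite trees for the $\mathbb{H}^{2|2}$-model, a toy model in which the relevant field is exactly a one-type branching random walk. For the Anderson model itself, we know of no earlier proof of multifractality on finite trees.

Our main result (Theorem \ref{thm: main}) computes the exponents of the averaged moments, with no restriction on the degree or on the strength of the disorder, and confirms their linear dependence on the position of the vertex. It implies that the mass at the root is carried by eigenfunctions with $|\psi_j(o)|^2=N^{-D+o(1)}$, where $D$ depends on the energy (Corollary \ref{cor: typical}). We show that $0<D<1$ almost everywhere on the absolutely continuous spectrum of the infinite tree (Proposition \ref{prop: phases}). Thus the multifractal regime covers the whole delocalised phase, and the amplitudes at the root are never ergodic.

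The method comes from the multitype growth-fragmentations of Da Silva and Pardo \cite{DP}. There, each particle is weighted by a Perron--Frobenius eigenvector evaluated at its type. Sums over particles are then controlled by a single Markov additive process, the spine, and by the convex logarithm of the leading eigenvalue. In our setting, $|\psi_j(o)|^{-2}$ is a sum over the tree of products of squared Green functions, and these Green functions play the part of the types (Section \ref{sec: spine}). The analogue of the mean matrix of \cite{DP} is the transfer operator of \cite{AAT}, whose symmetry is known from \cite{AAT,MF} and which was studied rigorously in \cite{Bap,AL}. The resulting formula is of the kind found for branching random walks and directed polymers \cite{Big,DS}.

The main obstacle is that the law of the types depends on the distance to the leaves, through a nonlinear recursion at a \emph{real} energy. Without disorder this recursion is a rotation and does not converge. We prove that it converges as soon as there is disorder (Theorem \ref{thm: types}). Uniqueness of its fixed point was obtained in \cite{AL} in the large-degree regime studied there. Our argument, given in the appendix, lifts the real recursion to the upper half-plane and combines conservation of current with a cancellation of phases.

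\tableofcontents

\section{The Anderson model on a finite tree}\label{sec: model}

We first express the eigenfunction moments through Green functions, and then describe the law of the latter.

\bigskip
\noindent\textbf{The model.}
Fix $K\ge2$. Let $\Tb_n$ be the tree of depth $n$, rooted at $o$, in which every vertex other than a leaf has $K$ children. We write $|x|$ for the depth of $x$ and $N$ for the number of vertices, so that $\log N=n\log K+O(1)$. Let $H_n$ be minus the adjacency matrix of $\Tb_n$ plus a diagonal matrix with i.i.d.\ entries $V_x$ of density $\rho$. The strength of the disorder is absorbed in $\rho$. The eigenvalues $E_j$ of $H_n$ are almost surely simple, and $\psi_j$ denote normalised eigenfunctions. We work under two assumptions.

\medskip
\textbf{Assumption A}: \textit{The density $\rho$ has bounded variation, and $\sup_u(1+u^2)\rho(u)<\infty$.}

\medskip
\textbf{Assumption B}: \textit{The energy $E$ belongs to $\Ucal:=\operatorname{supp}\rho+(-2\sqrt K,2\sqrt K)$.}

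\medskip
\noindent The adjacency matrix has norm less than $2\sqrt K$, so every eigenvalue of $H_n$ lies in $\Ucal$. We set
\[
\kappa:=\sup\{a>0:\Eb|V_o|^a<\infty\}\in[1,\infty].
\]

Let $\Hb$ be the open upper half-plane and $\Hbar=\Hb\cup\R$. We write $J(w)=-1/w$ and $\jb w=(1+|w|^2)^{1/2}$, and note that
\begin{equation}\label{eq: peetre}
\jb{w+w'}\le\sqrt2\jb w\jb{w'},\qquad \jb{Jw}=\jb w/|w|.
\end{equation}
The letter $U$ always stands for a copy of $E-V_o$. The constants $c,C>0$, and those implicit in $\lesssim$ and $\asymp$, may depend on $K,\rho,E$ and on exponents that have been fixed, but never on the size of the tree.

\bigskip
\noindent\textbf{Messages and eigenfunction moments.}
For neighbours $y\sim x$, delete the edge between them and restrict $H_n$ to the component of $y$. Let $X_{y\to x}$ be the diagonal Green function of this operator at $y$ and at energy $E$, and let $S_{y\to x}$ be its derivative in $E$. We call $(X,S)$ the \emph{message} from $y$ to $x$, and $X$ its \emph{type}. By the Schur complement formula,
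\begin{equation}\label{eq: recursion}
X=J(w),\qquad S=X^2Z,\qquad\text{where}\quad w=U+\sum_iX_i,\quad Z=1+\sum_iS_i.
\end{equation}
Here $U=E-V_y$, and $i$ runs over the messages sent to $y$ by its other neighbours. These messages and $U$ are independent. It is convenient to normalise $S$ as
\[
R:=S/\jb X^2=Z/\jb w^2.
\]
We write $X_h,S_h,Z_h,R_h$ for these quantities when $x$ is the parent of $y$ and $y$ is at distance $h$ from the leaves.

For a vertex $x$, let $\Sigma^x=\sum_{y\sim x}X_{y\to x}$ and $Z^x=1+\sum_{y\sim x}S_{y\to x}$. The following identity is a standard instance of spectral averaging.

\begin{Lem}\label{lem: rice}
For every measurable $f\ge0$ with $f(\cdot,0)=0$,
\[
\Eb\Big[\sum_jf\big(E_j,|\psi_j(x)|^2\big)\Big]=\int_\R\Eb\big[\rho(E+\Sigma^x)\,Z^xf(E,1/Z^x)\big]\dd E.
\]
\end{Lem}
\begin{proof}
The Green function of $H_n$ at $x$ is $(V_x-E-\Sigma^x)^{-1}$. The map $E\mapsto E+\Sigma^x$ is rational, does not involve $V_x$, and has derivative $Z^x\ge1$. The atoms of the spectral measure at $x$ are therefore the solutions of $E+\Sigma^x=V_x$, and they have mass $1/Z^x$. Integrate over $V_x$, changing variables on each interval between two poles.
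\end{proof}

\noindent In particular, for $q>0$, the measure $\Eb\sum_j|\psi_j(x)|^{2q}\delta_{E_j}$ has density
\begin{equation}\label{eq: Pq}
P_q(x,E):=\Eb\big[\rho(E+\Sigma^x)\,(Z^x)^{1-q}\big].
\end{equation}
These are the moments considered in \cite{TM,STM}, up to normalisation by the density of states.

By \eqref{eq: recursion}, every type $X$ has a density bounded by $\|\rho\|_\infty x^{-2}$. The next lemma therefore applies to sums of independent types.

\begin{Lem}\label{lem: sums}
Let $Y$ be the sum of $U$ and of at most $K+1$ other real variables with densities at most $Cx^{-2}$, all independent. Then $Y$ has a density $g\lesssim\jb u^{-2}$, whose total variation is at most that of $\rho$. There is a constant $A$ such that, for all $w\in\Hbar$,
\begin{equation}\label{eq: sums}
\Eb\big[\jb{w+Y}^{-2}\big]\lesssim\jb w^{-2},\qquad \Pb\big(|Y|\le A,\ |w+Y|\ge1/A\big)\ge1/2.
\end{equation}
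If one of the summands has a density $\gtrsim\jb x^{-2}$, then $g\gtrsim\jb u^{-2}$.
\end{Lem}
\begin{proof}
Convolution increases neither the supremum nor the total variation. If $Y=u$, one of the summands has modulus at least $|u|/(K+2)$, whence $g(u)\lesssim u^{-2}$. The first bound in \eqref{eq: sums} follows from the convolution formula for Cauchy densities, and the second from $g\lesssim\jb u^{-2}$. The last claim follows from \eqref{eq: peetre} and the tightness of the other summands.
\end{proof}

\bigskip
\noindent\textbf{The law of the types.}
For a law $\mu$ on $\Hbar$, let $\Psi\mu$ be the law of $J(U+\Gamma_1+\dots+\Gamma_K)$, where the $\Gamma_i$ have law $\mu$ and all variables are independent. The map $\Psi$ is weakly continuous, and $X_h$ has law $\Psi^{h+1}\delta_0$.

Let $\bar\mu$ be the law of $\Re\Gamma+\mathcal C\Im\Gamma$, where $\Gamma$ has law $\mu$ and $\mathcal C$ is an independent standard Cauchy variable. In other words, $\bar\mu$ is the harmonic measure on $\R$ seen from $\mu$. Cauchy laws are stable under sums and under $J$, a fact whose use in this context goes back to Lloyd \cite{Llo}. Hence
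\begin{equation}\label{eq: balayage}
\overline{\Psi\mu}=\Psi\bar\mu.
\end{equation}
Moreover $\int f\,\dd\mu\le\int f\,\dd\bar\mu$ when $f$ is bounded, subharmonic in $\Hb$ and continuous up to the boundary outside a finite set. Equality holds when $f$ is harmonic.

\begin{Thm}\label{thm: types}
Under Assumptions A and B, the following hold.
\begin{itemize}
\item[(i)] There exists $k_0$ such that, for all $k\ge k_0$ and all laws $p$ on $\R$, the law $\Psi^kp$ has a density between $c\jb x^{-2}$ and $C\jb x^{-2}$.
\item[(ii)] The map $\Psi$ has a unique fixed point $p_*$ among laws on $\R$, and $\Psi^kp\to p_*$ weakly for every law $p$ on $\R$.
\end{itemize}
\end{Thm}

The proof is given in the appendix. We denote by $g_h$ the density of the sum of $U$ and $K-1$ independent copies of $X_h$, and by $g$ the same density with $p_*$ in place of the law of $X_h$. Since $U$ has a density, $g_h\to g$ in $L^1$. Also $g\asymp\jb u^{-2}$ by Lemma \ref{lem: sums}.

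\section{The Markov additive spine}\label{sec: spine}

\subsection{Construction of the spine}

Unfolding \eqref{eq: recursion} writes $S$ as a sum, over all vertices, of products of squared types along paths. Let us follow one path. If a message of type $\theta$ enters a vertex, the outgoing message has type $J(\theta+Y)$, where $Y$ is the sum of $U$ and of the other incoming types. The outgoing value of $R$ is at least $\jb\theta^2/\jb{\theta+Y}^2$ times the incoming one. Given $\Theta_0$ and independent variables $Y_1,Y_2,\ldots$, we therefore set $\xi_0=0$ and
\[
\Theta_j=J(\Theta_{j-1}+Y_j),\qquad \xi_j=\xi_{j-1}+\log\frac{\jb{\Theta_{j-1}}^2}{\jb{\Theta_{j-1}+Y_j}^2}.
\]
Along any path of length $m$ directed towards the root,
\begin{equation}\label{eq: path}
R_{h+m}\ge\ee^{\xi_m}R_h,
\end{equation}
where $\Theta_0=X_h$, and the $Y_j$ have densities $g_{h+j-1}$ and are independent of the subtree at the start of the path. By \eqref{eq: peetre},
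\begin{equation}\label{eq: step}
|\xi_j-\xi_{j-1}|\le\log\big(2\jb{Y_j}^2\big).
\end{equation}

When all the $Y_j$ have density $g$, the pair $(\xi,\Theta)$ is a Markov additive process, which we call the \emph{spine}. We write $\mathtt P_\theta$ for its law started from $\Theta_0=\theta$. The chain $\Theta$ has $p_*$ as an invariant law.

\subsection{Spectral properties of the spine}

On the space $C_b(\R)$ of bounded continuous functions, consider
\[
T_sF(\theta):=\mathtt E_\theta\big[\ee^{s\xi_1}F(\Theta_1)\big]=\int_\R g(u-\theta)\frac{\jb\theta^{2s}}{\jb u^{2s}}F(Ju)\,\dd u.
\]
Let $T_{s,h}$ be the same operator with $g_h$ in place of $g$. For $s\in(0,1)$, H\"older's inequality and \eqref{eq: sums} give
\begin{equation}\label{eq: Tsh}
\|T_{s,h}-T_s\|\lesssim\|g_h-g\|_{L^1}^{1-s}\longrightarrow0,\qquad T_{s,h}\one_{[-A,A]}\ge c,
\end{equation}
where the second bound also uses \eqref{eq: step}. The \emph{Lyapunov exponent} is $L:=-\int\log|x|\,p_*(\dd x)$.

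\begin{Prop}\label{prop: PF}
For $s\in(-\frac12,1)$, there exist $\lambda(s)>0$ and $F_s\in C_b(\R)$, with $\inf F_s>0$, such that $T_sF_s=\lambda(s)F_s$. The function
\[
\Lambda(s):=\log\big(K\lambda(s)\big)
\]
is analytic and convex. It satisfies $\Lambda(0)=\log K$, $\Lambda'(0)=-2L$, and $\Lambda(s)=\Lambda(1-s)$ for $s\in(0,1)$.
\end{Prop}

\begin{proof}
By \eqref{eq: sums} and \eqref{eq: step}, $s\mapsto T_s$ is locally bounded and holomorphic on $-\frac12<\Re s<1$. Let $s$ be real. By continuity of translations in $L^1(\jb u^{-2s}\dd u)$, the operator $T_s$ maps bounded sets of Borel functions to locally equicontinuous families. Thus $\one_{[-M,M]}T_s$ is compact. On the other hand,
\[
\|T_s\one_{[-M,M]^c}\|\lesssim\sup_\theta\jb\theta^{2s}\int_{|u|<1/M}g(u-\theta)\,\dd u\lesssim1/M.
\]
Hence $T_s^2$ is compact. If $F\ge0$ is not identically zero, then $T_sF$ is continuous and positive, and so $\inf T_s^2F>0$ by \eqref{eq: sums} and \eqref{eq: step}.

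The Krein--Rutman theorem \cite[Theorem 19.3]{Dei} states that a compact operator with this positivity property has its spectral radius as a simple eigenvalue, with an eigenfunction bounded away from zero, and that the other eigenvalues have smaller modulus. We apply it to $T_s^2$, which commutes with $T_s$, and obtain $\lambda(s)$ and $F_s$. With the normalisation $p_*(F_s)=1$, both are analytic in $s$, by the perturbation theory of isolated simple eigenvalues \cite[Chapter VII]{Kat}. Comparing the constant function $1$ with $F_s$, we get
\begin{equation}\label{eq: mgf}
\mathtt E_\theta[\ee^{s\xi_m}]\asymp\lambda(s)^m,\qquad\text{uniformly in }\theta\text{ and }m.
\end{equation}
Convexity follows from H\"older's inequality.

Clearly $\lambda(0)=1$ and $F_0=1$. Differentiating $\lambda(s)=p_*(T_sF_s)$ at $0$ gives $\lambda'(0)=\mathtt E_{p_*}[\xi_1]$. Since $\xi_1=\log\Theta_1^2+\log\jb{\Theta_0}^2-\log\jb{\Theta_1}^2$, this equals $-2L$.

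For the symmetry, let $0<s<\frac12$. The chordal distance $d(\theta,u)=|\theta-u|/(\jb\theta\jb u)$ and the measure $\jb u^{-2}\dd u$ are invariant under $J$. Set $I_sF(\theta)=\int d(\theta,u)^{-2s}F(u)\jb u^{-2}\dd u$. This is convolution with an integrable kernel on the circle $\R\cup\{\infty\}$. Changing $u$ into $Ju$, and then $u$ into $u+Y_1$, we find
\[
T_sI_sF(\theta)=\jb\theta^{2s}\,\Eb\int|\theta+Y_1-u|^{-2s}\jb u^{2s-2}F(Ju)\,\dd u=I_sT_{1-s}F(\theta).
\]
So $I_sF_{1-s}$ is an eigenfunction of $T_s$, bounded away from $0$ and $\infty$, with eigenvalue $\lambda(1-s)$. By \eqref{eq: mgf}, $\lambda(1-s)=\lambda(s)$.
\end{proof}

\subsection{The Lyapunov exponent and the freezing point}

The next inequality is the reason why there is no ergodic phase. Its proof adapts an argument of Aizenman, Sims and Warzel \cite{ASW}. The relevance of the Lyapunov exponent to the question of ergodicity was pointed out, at a physical level, in \cite{KAI}.

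\begin{Prop}\label{prop: lyapunov}
We have $2L>\log K$.
\end{Prop}

\begin{proof}
Let $\Gamma^{(k)}$ have law $\Psi^k\delta_\ii$, and set $\ell_k=\Eb\log\Im\Gamma^{(k)}$ and $L_k=-\Eb\log|\Gamma^{(k)}|$. The function $\log|w|$ is the Poisson integral of its boundary values. By \eqref{eq: balayage}, Lemma \ref{lem: sums} and Theorem \ref{thm: types}, the $L_k$ are thus finite and converge to $L$. Let $y_1,\ldots,y_K$ be independent copies of $\Im\Gamma^{(k)}$. Since $\Im Jw=|Jw|^2\Im w$,
\[
\ell_{k+1}=\ell_k+\log K+\Delta_k-2L_{k+1},\qquad\Delta_k:=\Eb\log\frac{(y_1+\dots+y_K)/K}{(y_1\cdots y_K)^{1/K}}\ge0.
\]
By induction the $\ell_k$ are finite, and they are bounded above because $\ell_k\le-L_k$. It therefore suffices to show that $\inf_{k\ge1}\Delta_k>0$. This follows if $\Pb(|\log(y_1/y_2)|>\delta)\ge\frac14$ for some $\delta>0$ and all $k\ge1$.

Write $y_1=\Im\zeta/|U+\zeta|^2$, where $U$ is independent of $(\zeta,y_2)$. The variables $\Gamma^{(k)}$ are tight since $U$ has a bounded density. We may thus fix $B$ with $\Pb(|\zeta|\le B)\ge\frac12$ and $\Pb(|U|>B)\le\frac14$. Condition on $(\zeta,y_2)$ with $|\zeta|\le B$. The conditions $|U|\le B$ and $|\log(y_1/y_2)|\le\delta$ confine $(U+\Re\zeta)^2$ to an interval of length $O(\delta B^2)$. Their joint probability is $O(B\sqrt\delta)$, which is at most $\frac14$ for small $\delta$.
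\end{proof}

Being analytic, convex and not affine, $\Lambda$ is strictly convex. Hence $\Lambda(s)-s\Lambda'(s)$ is strictly decreasing on $(0,1)$. It tends to $\log K>0$ at $0$ and, by symmetry, to $\log K-2L<0$ at $1$. Its unique zero $\beta\in(0,1)$ is the \emph{freezing point}. The ratio $\Lambda(s)/s$ decreases on $(0,\beta]$ and increases on $[\beta,1)$. We define
\begin{equation}\label{eq: D}
v:=\min_{0<s<1}\frac{\Lambda(s)}s=\frac{\Lambda(\beta)}\beta=\Lambda'(\beta),\qquad D=D(E):=\frac{v_+}{\log K},
\end{equation}
where $v_+=\max(v,0)$. Since $\Lambda(s)/s\to\log K$ as $s\uparrow1$, we have $v<\log K$.

\section{The multifractal spectrum}\label{sec: main}

\subsection{Description of the exponents}

Set
\[
\tau_0(q):=\begin{cases}-\Lambda(q)_+/\log K&\text{if }0<q\le1-\beta,\\[1mm](q-1)D&\text{if }q\ge1-\beta,\end{cases}
\]
and
\[
\tau_1(q):=\begin{cases}\min\big\{0,\ \tau_0(q)+1-\Lambda(q)/\log K\big\}&\text{if }0<q<1,\\[1mm]0&\text{if }q\ge1.\end{cases}
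\]

\begin{Thm}\label{thm: main}
Suppose that Assumptions A and B hold, and let $x_n\in\Tb_n$ satisfy $|x_n|/n\to\sigma\in[0,1)$. For every real $q$ with $0<q\le1+K\kappa/2$,
\[
P_q(x_n,E)=N^{-(1-\sigma)\tau_0(q)-\sigma\tau_1(q)+o(1)}\qquad\text{as }n\to\infty.
\]
In particular, $P_q(o,E)=N^{-\tau_0(q)+o(1)}$.
\end{Thm}

\begin{Rk}
\begin{enumerate}
\item For uniform or Gaussian potentials, $\kappa=\infty$ and every $q>0$ is covered. The range always contains $(0,2]$.
\item The theorem concerns amplitudes at a prescribed vertex. Most vertices have $\sigma$ close to $1$, so there is no conflict with the Poisson statistics of \cite{AW06}.
\item We identify the exponents only. The theory of branching random walks suggests logarithmic corrections, which we do not prove.
\end{enumerate}
\end{Rk}

We draw two consequences before giving the proof in Section \ref{sec: proof}.

\subsection{Typical amplitudes and the phase diagram}

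The moments $P_q$ are averaged over the disorder. The first consequence shows that $D$ also describes a typical sample.

\begin{Cor}\label{cor: typical}
Under Assumption A, let $|x_n|/n\to\sigma\in[0,1)$ and $\varepsilon>0$. Then
\[
\sum_j|\psi_j(x_n)|^2\,\one\Big\{\Big|\frac{\log|\psi_j(x_n)|^{-2}}{\log N}-(1-\sigma)D(E_j)\Big|>\varepsilon\Big\}\longrightarrow0\qquad\text{in }L^1.
\]
\end{Cor}

\begin{proof}
Write $x=x_n$. By Lemma \ref{lem: rice}, the expectation of this sum is the integral over $E\in\Ucal$ of
\begin{equation}\label{eq: bad}
\Eb\Big[\rho(E+\Sigma^x)\,\one\big\{|\log Z^x-(1-\sigma)D(E)\log N|>\varepsilon\log N\big\}\Big]\le\|\rho\|_\infty.
\end{equation}
Fix $E$. For small $t>0$ we have $\tau_0(1\pm t)=\pm tD$ and $\tau_1(1\pm t)=0$, the latter because $v_+<2L$. Markov's inequality and Theorem \ref{thm: main} with $q=1\pm t$ then bound the expectation in \eqref{eq: bad} by $N^{-\varepsilon t+o(1)}$. Dominated convergence handles any bounded set of energies. Large energies contribute little, uniformly in $n$, since $\sum_j|\psi_j(x)|^2(E_j-V_x)^2\le K+1$.
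\end{proof}

We now locate the regime $0<D<1$. Let $\Gamma(z)$ be the Green function at the root of the infinite tree. For almost every $E$, the limit $\Gamma(E+\ii0)$ exists almost surely, and its law is a fixed point of $\Psi$. The absolutely continuous spectrum is carried by the energies at which this law is not supported on $\R$, see \cite{AW13}.

\begin{Prop}\label{prop: phases}
Under Assumptions A and B, the following hold.
\begin{itemize}
\item[(i)] $2-2L/\log K\le D<1$.
\item[(ii)] $D>0$ if and only if $K\lambda(\frac12)>1$.
\item[(iii)] If $\Psi$ has a fixed point $\mu$ with $\mu(\Hb)>0$, then $D>0$.
\end{itemize}
In particular, $0<D(E)<1$ for almost every $E$ such that $\Pb(\Im\Gamma(E+\ii0)>0)>0$.
\end{Prop}

\begin{proof}
We have seen that $v<\log K$. By convexity and symmetry, $\Lambda(s)\ge\log K-2L\min(s,1-s)$. As $2L>\log K$, the right-hand side divided by $s$ is minimal at $s=\frac12$. This gives (i). Part (ii) holds because $\Lambda$ is minimal at $\frac12$.

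For (iii), note that $\bar\mu=p_*$ by \eqref{eq: balayage} and Theorem \ref{thm: types}. Let
\[
h(w)=(\Im w)^{1/2}\int_\R|w-u|^{-1}\jb u^{-1}F_{1/2}(u)\,\dd u,\qquad w\in\Hb,
\]
and $h=0$ on $\R$. This function is positive on $\Hb$, and bounded by the Cauchy--Schwarz inequality. Changing $u$ into $Ju$ gives
\begin{equation}\label{eq: hJ}
h(Jw)=(\Im w)^{1/2}\int_\R|w-u|^{-1}\jb u^{-1}F_{1/2}(Ju)\,\dd u.
\end{equation}
Hence $\Eb\,h(J(w+Y))=\lambda(\frac12)h(w)$ when $Y$ has density $g$.

Let $\Gamma_1,\ldots,\Gamma_K$ be independent with law $\mu$, and write $y_i=\Im\Gamma_i$ and $w=U+\sum_i\Gamma_i$. When $y_1>0$, the function $\zeta\mapsto|\Gamma_1+\zeta-u|^{-1}$ is bounded and subharmonic on $\Hbar$. So replacing $Y$ by $U+\Gamma_2+\dots+\Gamma_K$ in $|\Gamma_1+Y-u|^{-1}$ can only decrease its expectation. By \eqref{eq: hJ} and symmetry in the indices,
\[
K\lambda(\tfrac12)\,\mu(h)\ge\Eb\Big[\sum_{i=1}^K\Big(\frac{y_i}{\Im w}\Big)^{1/2}h(Jw);\ \Im w>0\Big]>\Eb[h(Jw)]=\mu(h).
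\]
The inequality is strict because two of the $y_i$ are positive with positive probability. We conclude by (ii).
\end{proof}

\begin{Rk}
The equation $K\lambda(\frac12)=1$ is the criterion of \cite{AAT} for the mobility edge. Energies satisfying (iii) exist at weak disorder by \cite{Kle,AW13}. For a centred Cauchy potential of width $W$, the law $p_*$ is Cauchy and $L=-\log|\zeta|$, where $\zeta\in\Hb$ solves $K\zeta^2+(E+\ii W)\zeta+1=0$. Part (i) then gives $0<D(0)<1$ for all $0<W<K-1$, and $D(E)\to1$ as $W\to0$ when $|E|<2\sqrt K$.
\end{Rk}

\subsection{Proof of Theorem \ref{thm: main}}\label{sec: proof}

For $t<1$, let $\Phi(t):=-\tau_0(1-t)\log K$. By the symmetry of $\Lambda$, this is $tv_+$ for $t\le\beta$, and $\Lambda(t)_+$ for $t\ge\beta$. The first two steps show that
\begin{equation}\label{eq: moments}
\lim_{h\to\infty}\frac1h\log\Eb[R_h^t]=\Phi(t),\qquad0<t<1.
\end{equation}

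\step{Upper bound on positive moments.}
For $s\in(0,1)$, consider the type-weighted moment $M_h=\Eb[R_h^sF_s(X_h)]\asymp\Eb[R_h^s]$. In \eqref{eq: recursion} we have $Z^s\le1+\sum_iS_i^s$. Singling out each child in turn and using \eqref{eq: Tsh}, we get
\[
M_{h+1}\le C+K\,\Eb\big[R_h^s\,T_{s,h}F_s(X_h)\big]\le C+\big(K\lambda(s)+o(1)\big)M_h.
\]
Since $R_0\le1$, it follows that $\Eb[R_h^s]\le\ee^{h\Lambda(s)_++o(h)}$. This is the upper bound in \eqref{eq: moments} for $t\ge\beta$. For $t<\beta$, apply Jensen's inequality with $s=\beta$.

\step{Lower bound on large values.}
We claim that for $s\in(0,1)$ and $a<\Lambda'(s)$,
\begin{equation}\label{eq: LD}
\liminf_{h\to\infty}\frac1h\log\Pb\big(R_h\ge\ee^{ah}\big)\ge\min\{0,\Lambda(s)-s\Lambda'(s)\}.
\end{equation}
We also claim that these probabilities are bounded away from $0$ for large $h$ when $s<\beta$.

Fix a small $\varepsilon>0$, so that $a':=\Lambda'(s)-\varepsilon>a$. Tilt $\mathtt P_\theta$ by the Wald martingale
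\[
\lambda(s)^{-m}\,\ee^{s\xi_m}\,F_s(\Theta_m)/F_s(\theta).
\]
By \eqref{eq: mgf}, the tilted expectation of $\ee^{r\xi_m}$ is of order $\ee^{m(\Lambda(s+r)-\Lambda(s))}$ for small real $r$. Chernoff's bound shows that $|\xi_m/m-\Lambda'(s)|\le\varepsilon$ with tilted probability tending to $1$, uniformly in $\theta$. Undoing the tilt, we obtain for large $m$
\[
\inf_\theta K^m\,\mathtt P_\theta(\xi_m\ge a'm)\ge2\gamma,\qquad\gamma:=\ee^{m(\Lambda(s)-s\Lambda'(s)-\varepsilon)}.
\]
Fix such an $m$. As $g_h\to g$ in $L^1$, there is $h_0$ such that for $h\ge h_0$ the same bound holds, with $\gamma$ in place of $2\gamma$, when the $Y_j$ have densities $g_{h+j-1}$.

Now consider a tree of height $h+m$ and its $K^m$ vertices $y$ at depth $m$. Let $b>0$ and $u=\min\{\Pb(R_h\ge b),\gamma K^{-2m}\}$. Using extra independent randomness, choose independent events $B_y$ of probability exactly $u$, such that $B_y$ depends only on the subtree of $y$ and on that randomness, and implies that the message from $y$ has $R\ge b$. Let $C_y$ be the event that $\xi_m\ge a'm$ along the path from $y$ to the root. Then $\Pb(B_y\cap C_y)\ge\gamma K^{-m}u$. By \eqref{eq: path} and Bonferroni's inequality,
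\[
\Pb\big(R_{h+m}\ge b\,\ee^{a'm}\big)\ge\gamma u-\tfrac12K^{2m}u^2\ge\tfrac\gamma2\min\big\{\Pb(R_h\ge b),\gamma K^{-2m}\big\}.
\]
We iterate from each $h\in[h_0,h_0+m)$, with $b$ small. After $k$ iterations the probability is at least $c\min(1,\gamma/2)^k$. Letting $m\to\infty$ and then $\varepsilon\to0$ proves \eqref{eq: LD}. If $s<\beta$, we can arrange that $\gamma\ge2$, which gives the second claim.

Taking $s=\max(t,\beta)$ in \eqref{eq: LD} shows that $\Eb[R_h^t]$ grows at rate at least $\Lambda(t)$ if $t\ge\beta$, and at least $tv$ if $t\le\beta$. Also $\Eb[R_h^t]\ge c$, because $R\ge\jb w^{-2}$. This proves \eqref{eq: moments}.

\step{Negative moments.}
We next show that for real $r$ with $0<r\le K\kappa/2$,
\begin{equation}\label{eq: negative}
\Eb[Z_h^{-r}]\le\ee^{-rv_+h+o(h)}.
\end{equation}
Since $Z_h\ge1$, we may assume that $v>0$, and it is enough to treat $r<K\kappa/2$. Let $n_h(r)=\Eb[(1+S_h)^{-r}]$, and call $r$ \emph{admissible} if $n_h(r)\le\ee^{-rvh+o(h)}$.

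First, every $r\le\frac14$ is admissible. Indeed, let $0<a<v$ and $k=\lfloor\delta h\rfloor$, with $\delta\in(0,1)$. By the previous step with $s$ slightly less than $\beta$, each of the $K^k$ vertices $y$ at depth $k$ independently sends a message with $R\ge\ee^{a(h-k)}$, with probability at least $c$. If $y$ does so, then $S_h\ge R_h\ge\ee^{a(h-k)+\xi_k}$ along its path. By \eqref{eq: step}, $\Eb[\ee^{-r\xi_k}]\le C^k$. Summing over $y$,
\[
n_h(r)\le(1-c)^{K^k}+(KC)^k\,\ee^{-ra(h-k)}.
\]
It remains to let $\delta\to0$ and $a\to v$.

Second, in \eqref{eq: recursion} we have $Z\ge\prod_i(1+S_i)^{1/K}$, so that
\begin{equation}\label{eq: product}
\Eb[Z_{h+1}^{-r}]\le n_h(r/K)^K.
\end{equation}
Writing $S_i=X_i^2Z_i$ for the incoming messages, we also have
\[
\frac1S=\frac{w^2}Z\lesssim\frac{U^2}Z+\sum_i\frac{X_i^2}Z\le\frac{U^2}Z+\sum_i\frac1{Z_i}.
\]
As $U$ is independent of $Z$, this yields $n_{h+1}(r)\lesssim n_h(r/K)^K+n_{h-1}(r/K)^K$ whenever $2r<\kappa$. By induction, every $r<\kappa/2$ is admissible. Then \eqref{eq: negative} follows from \eqref{eq: product}.

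\step{The case $q<1$.}
Write $x=x_n$, $\ell=|x|$ and $t=1-q$. Given the message from a neighbour $y$ of $x$, the conditional expectation of $\rho(E+\Sigma^x)$ is the density at $-X_{y\to x}$ of the sum of $U$ and the other incoming types. One of those comes from a child of $x$, at distance $n-\ell-1\to\infty$ from the leaves. By Theorem \ref{thm: types}(i) and Lemma \ref{lem: sums}, this density is of order $\jb{X_{y\to x}}^{-2}$. Hence \eqref{eq: Pq} gives
\begin{equation}\label{eq: reduction}
P_1(x,E)\asymp1,\qquad P_q(x,E)\asymp1+\sum_{y\sim x}\Eb\big[R_{y\to x}^t\jb{X_{y\to x}}^{2t-2}\big].
\end{equation}
Each term in the sum is at most $\Eb[R_{y\to x}^t]$. By the second bound in \eqref{eq: Tsh}, it is at least $c\,\Eb[(R')^t]$, where $R'$ belongs to the message one step earlier along the path. In view of \eqref{eq: moments}, the children of $x$ thus contribute $\ee^{(1-\sigma)\Phi(t)n+o(n)}$.

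For the parent, let $o=y_0,\ldots,y_\ell=x$ be the path to $x$. Let $m_k$ be the expectation of $R^tF_t(X)$ for the message from $y_k$ to $y_{k+1}$, and let $m_{-1}=0$. Besides the message from $y_{k-1}$, the vertex $y_k$ receives $K-1$ independent copies of $(X_{n-k-1},S_{n-k-1})$. Arguing as in the first step, and using \eqref{eq: sums} for these $K-1$ terms, we get
\[
\big(\lambda(t)-o(1)\big)m_{k-1}\le m_k\le\big(\lambda(t)+o(1)\big)m_{k-1}+C\big(1+\Eb[R_{n-k-1}^t]\big).
\]
The $o(1)$ terms are uniform in $k<\ell$, because $n-k\ge n-\ell\to\infty$. The upper bound gives
\[
m_{\ell-1}\le\ee^{o(n)}\max_{0\le k\le\ell}\lambda(t)^{\ell-k}\,\ee^{(n-k)\Phi(t)},
\]
and the maximum is attained at $k=0$ or $k=\ell$. The value at $k=\ell$ has the same exponent as the contribution of the children, and so does the value at $k=0$ if $\sigma=0$. If $\sigma>0$, the value at $k=0$ is matched by the lower bound, since $m_0\ge c\,\Eb[R_{n-1}^t]$ by \eqref{eq: peetre}. Altogether,
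\begin{equation}\label{eq: final}
\lim_{n\to\infty}\frac1n\log P_{1-t}(x,E)=(1-\sigma)\Phi(t)+\sigma\big(\Phi(t)+\log\lambda(t)\big)_+.
\end{equation}
Since $\log\lambda(t)=\Lambda(q)-\log K$, this is the announced formula.

\step{The case $q\ge1$.}
The case $q=1$ is contained in \eqref{eq: reduction}. Let $r=q-1>0$. Keeping only the children of $x$ in $Z^x$ and using \eqref{eq: negative}, we get
\[
P_q(x,E)\le\|\rho\|_\infty\,\Eb[Z_{n-\ell}^{-r}]\le\ee^{-r(1-\sigma)v_+n+o(n)}.
\]
For the converse, note that $v_+<\log K<2L=-\lambda'(0)$. For small $t>0$, the right-hand side of \eqref{eq: final} therefore equals $(1-\sigma)tv_+$. Jensen's inequality, under the probability measure weighted by $\rho(E+\Sigma^x)/P_1(x,E)$, gives
\[
\frac{P_q(x,E)}{P_1(x,E)}\ge\Big(\frac{P_{1-t}(x,E)}{P_1(x,E)}\Big)^{-r/t}=\ee^{-r(1-\sigma)v_+n+o(n)}.
\]
This completes the proof of Theorem \ref{thm: main}.\qed

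\section{Appendix: convergence of the real recursion}

This appendix proves Theorem \ref{thm: types}. It uses only Lemma \ref{lem: sums} and the properties of $\mu\mapsto\bar\mu$ stated in Section \ref{sec: model}. By Assumptions A and B, we may fix an open interval $I\subset(-2\sqrt K,2\sqrt K)$ on which the density of $U$ is bounded away from zero.

\subsection{Two-sided bounds on the densities}

We prove part (i). For every law $p$ on $\R$, the density of $\Psi p$ is at most $\|\rho\|_\infty x^{-2}$. Since $J$ preserves $\jb x^{-2}\dd x$, Lemma \ref{lem: sums} shows that $\Psi^2p$ belongs to the weakly compact set $\mathcal K$ of laws with density at most $C\jb x^{-2}$.

Let $\phi_u(x)=J(u+Kx)$, and view supports as closed subsets of the circle $\R\cup\{\infty\}$. If $x\in\operatorname{supp}p$ and $u\in I$, then $\phi_u(x)\in\operatorname{supp}\Psi p$. The M\"obius map $\phi_u$ is elliptic, and its rotation number $\pm\pi^{-1}\arccos(u/(2\sqrt K))$ is not constant on $I$. The displacement of the $k$-th iterate of a lifted circle homeomorphism differs from $k$ times its rotation number by less than one turn. So there is $k_1$ such that, for every $x$, the curve $u\mapsto\phi_u^{k_1}(x)$, $u\in I$, covers the circle. Hence $\Psi^{k_1}p$ always has full support.

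The set $\Psi^{k_1}\mathcal K$ is compact and contains $\Psi^kp$ for all $k\ge k_1+2$. By compactness, its elements give uniformly positive mass to any fixed open interval. For $k\ge k_1+2$, the density of $U+X_1+\dots+X_K$, with the $X_i$ of law $\Psi^kp$, is therefore bounded below on compact sets, uniformly in $k$ and $p$. It follows that $\Psi^{k+1}p$ has density $\gtrsim x^{-2}$ on $|x|\ge1$. One step later, the density of the sum is $\gtrsim\jb u^{-2}$ on all of $\R$, as we see by making one summand large. This proves (i) with $k_0=k_1+4$.

\subsection{The linearised recursion in the upper half-plane}

Let $\Pcal$ be the set of laws with a density between the two bounds in (i), and let $\Ncal$ be the set of laws $\mu$ on $\Hbar$ with $\bar\mu\in\Pcal$. Both sets are weakly compact. Indeed, $|\Re w+\mathcal C\Im w|\ge|w|$ with probability at least $\frac14$, which gives tightness of $\Ncal$.

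We consider functions $\varphi$ which are holomorphic on $\Hb$, continuous on $\Hbar$, and such that $\|\varphi\|:=\sup\jb w^2|\varphi(w)|<\infty$. We also write $\|\varphi\|_1=\int_\R|\varphi|$. The map $\varphi\mapsto\varphi^J$, where $\varphi^J(w)=w^{-2}\varphi(Jw)$, preserves both norms, although $\varphi^J$ may be discontinuous at $0$.

Given a law $\mu$ on $\Hbar$, let $Y_\mu=U+\Gamma_2+\dots+\Gamma_K$, with independent $\Gamma_i$ of law $\mu$. For $\varphi$ as above and $G\ge0$, set
\[
\Lcal_\mu\varphi(w)=K\,\Eb\big[\varphi^J(w+Y_\mu)\big],\qquad\Mcal_\mu G(w)=K\,\Eb\Big[\frac{G(J(w+Y_\mu))}{|w+Y_\mu|^2}\Big].
\]
Since $\varphi^J$ is bounded and holomorphic, $\Lcal_\mu=\Lcal_{\bar\mu}$. Clearly $|\Lcal_\mu\varphi|\le\Mcal_\mu|\varphi|$. By symmetry between the $K$ children and the identity $\Im Jw=\Im w/|w|^2$,
\begin{equation}\label{eq: current}
\int\Mcal_\mu G(w)\,\Im w\;\mu(\dd w)=\int G(w)\,\Im w\;\Psi\mu(\dd w).
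\end{equation}
This is the conservation of current familiar from \cite{ASW,AW13}. It says that $\Lcal_\mu$ does not expand in a weighted $L^1$ norm, despite the factor $K$. We shall upgrade it to a contraction using two lemmas.

\begin{Lem}\label{lem: smoothing}
For $p\in\Pcal$, we have $\|\Lcal_p\varphi\|_1\le K\|\varphi\|_1$ and $\|\Lcal_p\varphi\|\lesssim\|\varphi\|$. If $\tilde\varphi$ is obtained from $\varphi$ by applying three such operators, then $\|\tilde\varphi\|+\sup_\Hb|\tilde\varphi'|\lesssim\|\varphi\|_1$.
\end{Lem}
\begin{proof}
The operator $\Lcal_p$ is $K$ times a convolution of $\varphi^J$ with a density $\lesssim\jb u^{-2}$ of bounded variation. This and \eqref{eq: sums} give the first two bounds. Let $\varphi_1,\varphi_2,\varphi_3$ be the successive images of $\varphi$. On $\R$ we have $|\varphi_1|\lesssim\|\varphi\|_1$, so $|\varphi_1^J(u)|\lesssim\|\varphi\|_1u^{-2}$, while $\|\varphi_1^J\|_1\le K\|\varphi\|_1$. Splitting the next convolution at $|u|=1$ gives $|\varphi_2(x)|\lesssim\|\varphi\|_1\jb x^{-2}$ on $\R$. This extends to $\Hb$ by the maximum principle for the bounded function $(w+\ii)^2\varphi_2(w)$. Finally, bounded variation gives $|\varphi_3'|\lesssim\sup|\varphi_2^J|\le\|\varphi_2\|$.
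\end{proof}

For $M>0$, let $\Fcal_M$ be the set of $\varphi$ with $\|\varphi\|_1=1$ and $\|\varphi\|+\sup_\Hb|\varphi'|\le M$. By the Arzel\`a--Ascoli theorem and dominated convergence, $\Fcal_M$ is compact for locally uniform convergence on $\Hbar$. It does not contain $0$.

\begin{Lem}\label{lem: gap}
For every $M$ there is $\delta>0$ such that, for all $\varphi\in\Fcal_M$ and $\mu\in\Ncal$,
\[
|\Lcal_\mu\Lcal_{\Psi\mu}\varphi|\le(1-\delta)\,\Mcal_\mu\Mcal_{\Psi\mu}|\varphi|\qquad\text{on }\Hbar.
\]
\end{Lem}
\begin{proof}
Let $Y=Y_{\Psi\mu}$ and
\[
\Delta(w):=\Mcal_{\Psi\mu}|\varphi|(w)-|\Lcal_{\Psi\mu}\varphi(w)|=K\Big(\Eb\big|\varphi^J(w+Y)\big|-\big|\Eb\,\varphi^J(w+Y)\big|\Big).
\]
This is jointly continuous in $(w,\varphi,\mu)$, because $\varphi^J$ is bounded and $Y$ has no atoms. We claim that it is positive. Otherwise, after multiplying $\varphi$ by a constant of modulus one, $\varphi^J(w+Y)\ge0$ almost surely. There are two cases.

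If $\mu$ is supported on $\R$, then $\mu\in\Pcal$ and $Y$ has a positive density on $\R$. So $\varphi^J\ge0$ almost everywhere on the line $w+\R$. Its integral along this line vanishes by Cauchy's theorem, which forces $\varphi=0$.

Otherwise the support of $\mu$ contains some $\zeta\in\Hb$, and that of $\Psi\mu$ contains the circular arc $J(I+K\zeta)$. The support of $Y$ then contains a translate of $I+J(I+K\zeta)$, which has non-empty interior. By the open mapping theorem $\varphi^J$ is constant, and it vanishes at infinity. Again $\varphi=0$, and the claim is proved.

By tightness of $\Ncal$, there is $B$ such that $\Pb(|Y_\mu|\le B,\,|w+Y_\mu|\ge1/B)\ge\frac12$ for all $w\in\Hbar$ and $\mu\in\Ncal$. By compactness, $\Delta\ge c$ on $\{|w|\le B\}$, uniformly in $\varphi$ and $\mu$. Therefore
\[
\M_{}\mskip0mu\kern-0pt\Mcal_\mu\Mcal_{\Psi\mu}|\varphi|(w)-|\Lcal_\mu\Lcal_{\Psi\mu}\varphi(w)|\ge\Mcal_\mu\Delta(w)\gtrsim\jb w^{-2}.
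\]
On the other hand, $\jb\zeta^{-2}$ is comparable on $\Hbar$ to the bounded subharmonic function $|\zeta+\ii|^{-2}$. Hence, by \eqref{eq: sums},
\[
\Mcal_\mu\jb\cdot^{-2}(w)=K\,\Eb\jb{w+Y_\mu}^{-2}\lesssim\Eb\jb{w+Y_{\bar\mu}}^{-2}\lesssim\jb w^{-2},
\]
and likewise for $\Psi\mu$. So $\Mcal_\mu\Mcal_{\Psi\mu}|\varphi|(w)\lesssim\jb w^{-2}$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm: types}(ii)}

Fix an integer $j\ge1$ and let $f(w)=\big(\frac{w-\ii}{w+\ii}\big)^j$. We show that there is $\vartheta<1$ such that, for all laws $p,p'$ on $\R$,
\begin{equation}\label{eq: contraction}
\Big|\int f\,\dd\Psi^np-\int f\,\dd\Psi^np'\Big|\le C_j\,\vartheta^n.
\end{equation}
These functions and their conjugates are the non-trivial characters of the circle $\R\cup\{\infty\}$. Taking $p'=\Psi^mp$ and using the compactness of $\Pcal$, we see that \eqref{eq: contraction} implies the convergence of $\Psi^np$ to a limit which does not depend on $p$. By continuity of $\Psi$, this limit is the unique fixed point.

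\step{Linearisation.}
For $t\in[0,1]$, let $p_k=\Psi^k((1-t)p+tp')$. Define $f_n=f$ and $f_k(w)=K\,\Eb[f_{k+1}(J(w+Y_{p_k}))]$. The law $p_k$ is a polynomial in $t$, and the chain rule gives
\[
\frac{\dd}{\dd t}\int f\,\dd p_n=\int f_0\,\dd(p'-p).
\]
For $k\ge k_0$ we have $p_k\in\Pcal$, and $\varphi_k:=f_k'$ satisfies $\varphi_k=\Lcal_{p_k}\varphi_{k+1}$, with $\|\varphi_n\|\le2j$. Write $a_k=\|\varphi_k\|_1$. The oscillation of $f_0$ on $\R$ is at most $K^{k_0}$ times that of $f_{k_0}$, hence at most $K^{k_0}a_{k_0}$. It thus suffices to prove that $a_{k_0}\le C_j\vartheta^n$, uniformly in $t,p,p'$.

\step{Good times.}
Consider the $m=\lfloor(n-k_0)/3\rfloor$ times $k=k_0,k_0+3,\ldots$ with $k+3\le n$. We always have $a_k\le K^3a_{k+3}$. Call $k$ \emph{good} if $a_{k+3}<4K^3a_k$. If at most $m/2$ of the times are good, then
\[
a_{k_0}\le K^2\,(K^3)^{m/2}\,(4K^3)^{-m/2}\,a_n\le C_j2^{-m},
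\]
and we are done. So assume that more than $m/2$ times are good, and let $k_*$ be the first one. Then $a_{k_0}\le a_{k_*}$. By Lemma \ref{lem: smoothing}, there is a constant $M$ such that $\varphi_k/a_k\in\Fcal_M$ at every good time $k$.

\step{Lifting the recursion.}
Let $\nu$ be the normalised hyperbolic area measure on the hyperbolic disc of radius $1$ centred at $\ii$. By rotation invariance, $\bar\nu$ is the standard Cauchy law. Since $p_{k_*}\in\Pcal$, there is $c_0>0$, depending only on $\Pcal$, such that
\[
\mu_{k_*}:=p_{k_*}-c_0\bar\nu+c_0\nu
\]
is a probability measure on $\Hbar$ with $\mu_{k_*}\ge c_0\nu$. Set $\mu_{k+1}=\Psi\mu_k$. By \eqref{eq: balayage}, $\bar\mu_k=p_k$ for all $k\ge k_*$. In particular, $\mu_k\in\Ncal$ and $\varphi_k=\Lcal_{\mu_k}\varphi_{k+1}$. Define
\[
b_k:=\int|\varphi_k(w)|\,\Im w\;\mu_k(\dd w).
\]
By \eqref{eq: current}, $b_k\le b_{k+1}$. By Lemma \ref{lem: gap}, $b_{k-2}\le(1-\delta)b_k$ at each good time $k>k_*$. At one end, $b_n\le\|\varphi_n\|\le2j$. At the other, $b_{k_*}\ge c\,a_{k_*}$, because $\varphi\mapsto\int|\varphi(w)|\Im w\,\nu(\dd w)$ is continuous and positive on the compact set $\Fcal_M$. We conclude that
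\[
a_{k_0}\le a_{k_*}\le C_j(1-\delta)^{m/2-1}.
\]
This proves \eqref{eq: contraction}, and with it Theorem \ref{thm: types}.\qed

\begin{thebibliography}{ASW06}

\bibitem[AAT73]{AAT}
R.~Abou-Chacra, P.~W. Anderson, and D.~J. Thouless.
\newblock A selfconsistent theory of localization.
\newblock {\em J. Phys. C}, {\bf 6}:1734--1752, 1973.

\bibitem[AL25]{AL}
A.~Aggarwal and P.~Lopatto.
\newblock Mobility edge for the Anderson model on the Bethe lattice.
\newblock {\em arXiv:2503.08949}, 2025.

\bibitem[ASW06]{ASW}
M.~Aizenman, R.~Sims, and S.~Warzel.
\newblock Stability of the absolutely continuous spectrum of random Schr\"odinger operators on tree graphs.
\newblock {\em Probab. Theory Related Fields}, {\bf 136}:363--394, 2006.

\bibitem[AW06]{AW06}
M.~Aizenman and S.~Warzel.
\newblock The canopy graph and level statistics for random operators on trees.
\newblock {\em Math. Phys. Anal. Geom.}, {\bf 9}:291--333, 2006.

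\bibitem[AW13]{AW13}
M.~Aizenman and S.~Warzel.
\newblock Resonant delocalization for random Schr\"odinger operators on tree graphs.
\newblock {\em J. Eur. Math. Soc.}, {\bf 15}:1167--1222, 2013.

\bibitem[Bap14]{Bap}
V.~Bapst.
\newblock The large connectivity limit of the Anderson model on tree graphs.
\newblock {\em J. Math. Phys.}, {\bf 55}:092101, 2014.

\bibitem[Big77]{Big}
J.~D. Biggins.
\newblock Chernoff's theorem in the branching random walk.
\newblock {\em J. Appl. Probab.}, {\bf 14}:630--636, 1977.

\bibitem[BT20]{BT}
G.~Biroli and M.~Tarzia.
\newblock Anomalous dynamics on the ergodic side of the many-body localization transition and the glassy phase of directed polymers in random media.
\newblock {\em Phys. Rev. B}, {\bf 102}:064211, 2020.

\bibitem[Dei85]{Dei}
K.~Deimling.
\newblock {\em Nonlinear functional analysis}.
\newblock Springer, 1985.

\bibitem[DP21]{DP}
W.~Da Silva and J.~C. Pardo.
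\newblock Multitype self-similar growth-fragmentation processes.
\newblock {\em arXiv preprint}, 2021.

\bibitem[DS88]{DS}
B.~Derrida and H.~Spohn.
\newblock Polymers on disordered trees, spin glasses, and traveling waves.
\newblock {\em J. Stat. Phys.}, {\bf 51}:817--840, 1988.

\bibitem[KAI18]{KAI}
V.~E. Kravtsov, B.~L. Altshuler, and L.~B. Ioffe.
\newblock Non-ergodic delocalized phase in Anderson model on Bethe lattice and on regular graph.
\newblock {\em Ann. Physics}, {\bf 389}:148--191, 2018.

\bibitem[Kat76]{Kat}
T.~Kato.
\newblock {\em Perturbation theory for linear operators}.
\newblock Springer, second edition, 1976.

\bibitem[Kle98]{Kle}
A.~Klein.
\newblock Extended states in the Anderson model on the Bethe lattice.
\newblock {\em Adv. Math.}, {\bf 133}:163--184, 1998.

\bibitem[LL26]{LL}
S.~Liu and P.~Lopatto.
\newblock Mobility edge for the Anderson model on random regular graphs.
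\newblock {\em arXiv:2603.14230}, 2026.

\bibitem[Llo69]{Llo}
P.~Lloyd.
\newblock Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states.
\newblock {\em J. Phys. C}, {\bf 2}:1717--1725, 1969.

\bibitem[MF91]{MF}
A.~D. Mirlin and Y.~V. Fyodorov.
\newblock Localization transition in the Anderson model on the Bethe lattice: spontaneous symmetry breaking and correlation functions.
\newblock {\em Nuclear Phys. B}, {\bf 366}:507--532, 1991.

\bibitem[MG11]{MG}
C.~Monthus and T.~Garel.
\newblock Anderson localization on the Cayley tree: multifractal statistics of the transmission at criticality and off criticality.
\newblock {\em J. Phys. A}, {\bf 44}:145001, 2011.

\bibitem[PW24]{PW}
R.~Poudevigne-Auboiron and P.~Wildemann.
\newblock $\mathbb{H}^{2|2}$-model and vertex-reinforced jump process on regular trees: infinite-order transition and an intermediate phase.
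\newblock {\em Comm. Math. Phys.}, {\bf 405}, 2024.

\bibitem[STM17]{STM}
M.~Sonner, K.~S. Tikhonov, and A.~D. Mirlin.
\newblock Multifractality of wave functions on a Cayley tree: from root to leaves.
\newblock {\em Phys. Rev. B}, {\bf 96}:214204, 2017.

\bibitem[TM16]{TM}
K.~S. Tikhonov and A.~D. Mirlin.
\newblock Fractality of wave functions on a Cayley tree: difference between tree and locally treelike graph without boundary.
\newblock {\em Phys. Rev. B}, {\bf 94}:184203, 2016.

\end{thebibliography}

\end{document}
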